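\documentclass[11pt, leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\height}{\mathrm{ht}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}
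\title[Log-concavity of modular weight multiplicities and string functions]{Log-concavity of modular weight multiplicities\\ and of affine string functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any field. We prove a four-term inequality and a Hodge index inequality for the weight multiplicities of simple graded modules, over a class of algebras that includes enveloping algebras of Lie algebras and superalgebras. The proofs use no character formula. We give three applications.
1)~In every characteristic $p$, the weight multiplicities of each restricted simple $GL_n$-module are log-concave along all lattice lines and monotone in the dominance order, and its normalized character is Lorentzian.
2)~For each simple highest weight $\widehat{\mathfrak{sl}}_n$-module, at any level, the string functions evaluated at $0<q<1$ are log-concave along all lattice lines, and are Lorentzian in the same sense.
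3)~In all other types, both log-concavity statements hold along an explicit finite-index sublattice, independent of the module and of $p$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, and statements and discussion of the main results}\label{S1}

Throughout, $\Bbbk$ is an arbitrary field, $[n]=\{1,\ldots,n\}$, and $\ep_1,\ldots,\ep_n$ is the standard basis of $\Z^n$. For $\beta\in\Z^n$ and $S\subseteq[n]$ we put $\beta(S)=\sum_{i\in S}\beta_i$. The simple module of highest weight $\lambda$, over a Kac--Moody algebra or over a reductive group, is written $L(\lambda)$. We use the root systems
\[
\Phi_A=\{\ep_i-\ep_j\mid i\neq j\},\qquad
\Phi_{BC}=\{\pm\ep_i\pm\ep_j\mid i\ne j\}\cup\{\pm\ep_i,\ \pm2\ep_i\mid i\in[n]\}.
\]

In this paper we show that the convexity of the weight-set of a simple module comes from a concavity property of its weight multiplicities. Theorem~\ref{thmA} is the general inequality. Theorems~\ref{thmB} and~\ref{thmC} work it out for type $A$ and for the other root systems. Theorem~\ref{thmD} contains our main applications, to simple modules in positive characteristic and over affine Kac--Moody algebras. We first recall the earlier results.

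\subsection*{From weight-sets to multiplicities}
Khare \cite{Khare} and Dhillon--Khare \cite{DK} proved that over every complex Kac--Moody algebra,
\[
\wt L(\lambda)\ =\ \mathrm{conv}_\R\big(\wt L(\lambda)\big)\cap(\lambda+Q),\qquad Q=\text{the root lattice}.
\]
Teja \cite{Teja} gave Minkowski difference formulas for the weights of all highest weight modules, and Khare--Teja \cite{KT} determined these weights completely. The paper \cite{Teja} also bounds multiplicities from below along the free directions of a module, and asks whether simple root strings of weights are unbroken. In characteristic $p$, Suprunenko \cite{Su} and Premet \cite{Pr} showed that a restricted simple module has the same weights as over $\C$, apart from small $p$ in types that are not simply laced.

The quantitative form of having unbroken strings is the following.

\begin{definition}
A function $m:\Z^n\to\R_{\geq0}$ is \emph{log-concave along} $\beta\in\Z^n$ if
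\[
m(\mu+i\beta)\,m(\mu+j\beta)\ \geq\ m(\mu)\,m\big(\mu+(i+j)\beta\big)\qquad\forall\ \mu\in\Z^n,\ i,j\in\Z_{\geq0}.
\]
Equivalently, each sequence $\big(m(\mu+j\beta)\big)_{j\in\Z}$ is log-concave and has no internal zeros.
\end{definition}

Okounkov \cite{Ok1} proved that multiplicities in finite-dimensional complex representations are log-concave asymptotically. His exact conjecture \cite{Ok2} for Littlewood--Richardson coefficients is false \cite{CDW}. For weight multiplicities one has the following exact result. Lorentzian polynomials are recalled in Subsection~\ref{S2.1}.

\begin{theorem}[Huh--Matherne--M\'esz\'aros--St.~Dizier \cite{HMMS}; Khare--Matherne--St.~Dizier \cite{KMS}]\label{known}
Let $V$ be a finite-dimensional simple module, a Verma module, or a parabolic Verma module over $\mathfrak{sl}_n(\C)$. Then the normalized shifted characters of $V$ are Lorentzian. Hence $\mu\mapsto\dim V_\mu$ is log-concave along every root.
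\end{theorem}

The Lorentzian property has since been proved for skew Schur polynomials and for skew Schur $P$- and $Q$-polynomials \cite{ND,Zh}. Log-concavity for counts of integer flows and of lattice points in unimodular polytopes, which include the Kostant partition function of type $A$, is studied in \cite{Ba,LM1,LM2}. These works concern explicitly known characters or counting functions. No comparable description is available for a general simple module in characteristic $p$. This leads to:

\begin{problem}\label{P1}
(a) Are the weight multiplicities of restricted simple modules in characteristic $p$ log-concave, or Lorentzian?\quad
(b) Is there an analogue over affine Kac--Moody algebras?\quad
(c) What is true outside type $A$, where log-concavity along roots can fail?
\end{problem}

\subsection*{A four-term inequality for simple modules}
We treat all three questions in one setting. Fix an abelian group $\Gamma$, group homomorphisms
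\[
\pi:\Gamma\to\Z^n\qquad\text{and}\qquad w:\Gamma\to(\R_{>0},\times),
\]
and a subset $\Phi\subseteq\Z^n$. The \emph{basic case} is $\Gamma=\Z^n$, $\pi=\mathrm{id}$, $w=1$. The general case is needed for affine algebras.

\begin{definition}\label{Dalg}
A \emph{$\Phi$-algebra} is a unital associative $\Gamma$-graded $\Bbbk$-algebra $U$, with a (possibly infinite) family of homogeneous generators $x_a$ and integers $d_a\geq0$, satisfying (i) and (ii) below. Here $U^{\leq r}$ is the span of the words $x_{a_1}\cdots x_{a_l}$ with $d_{a_1}+\cdots+d_{a_l}\leq r$.
\begin{itemize}
\item[(i)] $\pi(\deg x_a)\in\Phi\cup\{0\}$ for all $a$.
\item[(ii)] For all $a,b$ there is $q_{ab}\in\Bbbk^\times$ with $x_ax_b-q_{ab}x_bx_a\in U^{\leq d_a+d_b-1}$.
\end{itemize}
A $\Gamma$-graded $U$-module $L$ is \emph{admissible} if its \emph{multiplicity function}
\[
m(\mu)\ :=\sum_{\nu\in\pi^{-1}(\mu)}w(\nu)\dim L_\nu,\qquad\mu\in\Z^n,
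\]
is finite everywhere. It is \emph{simple} if $L\ne0$ and its only graded submodules are $0$ and $L$.
\end{definition}

In the basic case, $m(\mu)=\dim L_\mu$.

\begin{example}\label{Exalg}
(1) Let $\mathfrak a$ be a $\Gamma$-graded Lie algebra or Lie superalgebra whose degrees are mapped by $\pi$ into $\Phi\cup\{0\}$. Then $U(\mathfrak a)$ is a $\Phi$-algebra: take a homogeneous basis of $\mathfrak a$, with $d_a=1$ and $q_{ab}=\pm1$. Thus $\mathfrak{gl}_n$, $\mathfrak{gl}(r|n-r)$ and $\mathfrak q(n)$ give $\Phi_A$-algebras. The orthogonal, symplectic and orthosymplectic algebras give $\Phi_{BC}$-algebras.

(2) The Yangian $Y(\mathfrak{gl}_n)$ is a $\Phi_A$-algebra. So is the De Concini--Kac quantum group $U_v(\mathfrak{sl}_n)$ for each $v\in\C\setminus\{0,\pm1\}$, including roots of unity. See Lemma~\ref{Lquantum}.
\end{example}

\begin{definition}
A pair $(\beta,\gamma)$ of vectors in $\Z^n$ is \emph{$\Phi$-split} if every expression of $\beta+\gamma$ as a sum of elements of $\Phi$, with repetitions allowed, has a subsum equal to $\beta$. Empty sums are allowed.
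\end{definition}

\begin{thmx}\label{thmA}
Let $m$ be the multiplicity function of a simple admissible module over a $\Phi$-algebra, over any field. If $(\beta,\gamma)$ is $\Phi$-split, then
\begin{equation}\tag{A1}\label{A1}
m(\mu+\beta)\ m(\mu+\gamma)\ \ \geq\ \ m(\mu)\ m(\mu+\beta+\gamma)\qquad\forall\ \mu\in\Z^n.
\end{equation}
\end{thmx}

Theorem~\ref{thmA} is proved in Section~\ref{S3}. Its hypothesis on $(\beta,\gamma)$ involves only the set $\Phi$, and not the field, the algebra or the module.

\subsection*{Type $A$: all directions, and the Lorentzian property}
Our second result is proved in Section~\ref{S4}. Its part (B3) needs an argument beyond Theorem~\ref{thmA}.

\begin{thmx}\label{thmB}
Let $m$ be the multiplicity function of a simple admissible module over a $\Phi_A$-algebra.
\begin{itemize}
\item[(B1)] Inequality \eqref{A1} holds whenever $\beta([n])=\gamma([n])=0$ and
\[
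\beta(S)\,\gamma(S)\geq0\qquad\forall\ S\subseteq[n].
\]
In particular, $m$ is log-concave along every vector of the root lattice.
\item[(B2)] The support of $m$ is M-convex.
\item[(B3)] For every $\mu\in\Z^n$, the symmetric matrix $\big(m(\mu+\ep_i+\ep_j)\big)_{i,j\in[n]}$ has at most one positive eigenvalue.
\end{itemize}
Consequently, for every $\xi\in\Z^n$ the normalized shifted character
\[
P_\xi(z_1,\ldots,z_n)\ =\sum_{\kappa\in\Z_{\geq0}^n}m(\kappa-\xi)\,\frac{z_1^{\kappa_1}\cdots z_n^{\kappa_n}}{\kappa_1!\cdots\kappa_n!}
\]
is a Lorentzian polynomial.
\end{thmx}

The condition on the subsets $S$ in (B1) cannot be weakened (Proposition~\ref{Psharp}). The next consequence is a multiplicity version, for simple modules, of the freeness of weights studied in \cite{Teja}.

\begin{cor}\label{Cfree}
In Theorem~\ref{thmB}, assume the basic case. If the support of $m$ contains one ray $\mu+\Z_{\geq0}\beta$, then $m(\mu'+\beta)\geq m(\mu')$ for all $\mu'\in\Z^n$.
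\end{cor}

\subsection*{The other root systems}
Outside type $A$, exact log-concavity survives on the cosets of a sublattice. This answers Problem~\ref{P1}(c), and is proved in Section~\ref{S5}.

\begin{thmx}\label{thmC}
Let $m$ be the multiplicity function of a simple admissible module over a $\Phi$-algebra.
\begin{itemize}
\item[(C1)] Suppose $\Phi\subseteq\Phi_{BC}$. Then \eqref{A1} holds whenever $\beta,\gamma\in2\Z^n$ and
\[
(\beta\cdot u)(\gamma\cdot u)\geq0\qquad\forall\ u\in\{0,\pm1\}^n.
\]
In particular, $m$ is log-concave along every vector of $2\Z^n$.
\item[(C2)] Suppose $\Phi$ is finite. Let $D$ be the least common multiple of the nonzero minors of the matrix with columns $\Phi$, and let $k_\Phi=(|\Phi|+1)D$. Then $m$ is log-concave along every vector of $k_\Phi\Z^n$.
\end{itemize}
\end{thmx}

\subsection*{Modular representations and affine string functions}
For a finite irreducible reduced root system $\Phi$ with root lattice $Q$, we embed $Q$ in $\Z^n$. We use the usual coordinates in the classical types, so that $\Phi=\Phi_A$ or $\Phi\subseteq\Phi_{BC}$, and simple root coordinates otherwise. Functions on $Q$ are extended by zero. The following answers Problem~\ref{P1}(a) and (b).

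\begin{thmx}\label{thmD}
Let $m:Q\to\R_{\geq0}$ be either of the following functions.
\begin{itemize}
\item[(D1)] $m(\mu)=\dim L(\lambda)_{\lambda+\mu}$. Here $L(\lambda)$ is a simple module over the simply connected simple algebraic group of type $\Phi$, over an algebraically closed field of any characteristic $p>0$, and $\lambda$ is restricted: $0\leq\langle\lambda,\alpha^\vee\rangle<p$ for all simple roots $\alpha$.
\item[(D2)] $m(\mu)=\sum_{k\in\Z}\dim L(\lambda)_{\lambda+\mu-k\delta}\ q^k$. Here $L(\lambda)$ is any simple highest weight module over the complex untwisted affine Kac--Moody algebra of type $\Phi$, $\delta$ is the null root, and $0<q<1$.
\end{itemize}
If $\Phi$ is of type $A$, then all conclusions of Theorem~\ref{thmB} hold for $m$. In types $B$, $C$, $D$ the conclusion of \textup{(C1)} holds, and in every type that of \textup{(C2)} holds. Moreover, in case \textup{(D1)} for $SL_n$,
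\begin{equation}\tag{D3}\label{D3}
\dim L(\lambda)_\mu\ \geq\ \dim L(\lambda)_{\mu'}\qquad\text{for all dominant weights }\mu\preceq\mu'.
\end{equation}
\end{thmx}

\begin{remark}
(1) The case $\mu'=\lambda$ of \eqref{D3} is Suprunenko's theorem on weight-sets.

(2) Up to a power of $q$, the sums in (D2) are the string functions of Kac--Peterson \cite{KP}. The weight $\lambda$ need not be dominant or integral, and the critical level is allowed.

(3) For simple highest weight modules over $\mathfrak{sl}_n(\C)$, and over direct sums of such algebras, the last assertion of Theorem~\ref{thmB} is the statement conjectured in \cite[Conjecture 12]{HMMS} and \cite[Section 1]{KMS}.

(4) Example~\ref{Exsharp} shows that simplicity, restrictedness, the sum over $k$ in (D2), and the passage to a sublattice in (C1) are all needed. We do not determine the best sublattice in types $D$, $E$, $F$, $G$. We prove nothing for Kac--Moody algebras of indefinite type.
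\end{remark}

\subsection*{The method and its sources}
We degenerate $L$ to a module on which the generators commute up to scalars. Because $L$ is simple, the degeneration can be chosen semistable in the sense of King \cite{Ki}, for any prescribed stability condition and up to an arbitrarily small error (Proposition~\ref{Plangton}). This step adapts Langton's elementary modifications \cite{La}. Commutativity then allows us to compare the Harder--Narasimhan submodules attached to different weights (Lemma~\ref{Lshift}).

For Theorem~\ref{thmA}, this comparison is a linear form of the Pl\"unnecke--Ruzsa inequality \cite{Pl,Ru}. It follows the idea of Petridis' proof \cite{Pe}; see \cite{Le} for other linear versions. The proof of (B3) is modelled on the Bogomolov inequality for stable filtered local systems \cite{Mo}. None of these results is assumed below.

\section{Notations and preliminaries}\label{S2}

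\subsection{Notations for graded spaces and polynomials}\label{S2.1}
\begin{itemize}
\item All subspaces and submodules are $\Gamma$-graded.
\item For a graded space $X$ and $\mu\in\Z^n$, we put
\[
X[\mu]:=\bigoplus_{\pi(\nu)=\mu}X_\nu,\qquad |X|:=\sum_{\nu\in\Gamma}w(\nu)\dim X_\nu .
\]
So $m(\mu)=|L[\mu]|$. If $L$ is admissible, each $L_\nu$ is finite-dimensional, and each $L[\mu]$ has at most countably many nonzero components.
\item For a finitely supported $c:\Z^n\to\R$, we put $\langle c,X\rangle:=\sum_\mu c(\mu)\,|X[\mu]|$.
\item $\one_\mu$ is the indicator function of $\mu$, and $(\tau_\gamma c)(\mu):=c(\mu-\gamma)$. So $\tau_\gamma\one_\mu=\one_{\mu+\gamma}$.
\item A set $J\subseteq\Z^n$ is \emph{M-convex} if for all $\mu,\mu'\in J$ and $i$ with $\mu_i>\mu'_i$, there is $j$ with $\mu_j<\mu'_j$ such that $\mu-\ep_i+\ep_j$ and $\mu'+\ep_i-\ep_j$ both lie in $J$.
\item A homogeneous polynomial of degree $d$ with nonnegative coefficients is \emph{Lorentzian} \cite{BH} if its support is M-convex and the Hessian of each of its partial derivatives of order $d-2$ has at most one positive eigenvalue. The zero polynomial is included.
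\end{itemize}

\subsection{Good filtrations and degenerations}\label{S2.2}
Until the end of Section~\ref{S5}, $U$ is a $\Phi$-algebra and $L$ is a simple admissible $U$-module.

A \emph{good filtration} of $L$ is an increasing chain of subspaces $(F_r)_{r\in\Z}$ with two properties. First, $x_aF_r\subseteq F_{r+d_a}$ for all $a$ and $r$. Second, for each $\nu\in\Gamma$, the component $(F_r)_\nu$ is $0$ for $r\ll0$ and is $L_\nu$ for $r\gg0$. The corresponding \emph{degeneration} of $L$ is
\[
M\ =\ \bigoplus_{r\in\Z}\gr_r,\qquad \gr_r=F_r/F_{r-1}.
\]
\begin{itemize}
\item We have $\dim M_\nu=\dim L_\nu$ for all $\nu$. Hence $|M[\mu]|=m(\mu)$.
\item The generator $x_a$ induces an operator $y_a$ on $M$, mapping $\gr_r$ to $\gr_{r+d_a}$. Definition~\ref{Dalg}(ii) gives
\begin{equation}\label{Ecomm}
y_ay_b=q_{ab}\,y_by_a .
\end{equation}
\item A \emph{submodule} of $M$ is a $\Gamma$-graded subspace stable under all $y_a$. It need not be graded with respect to $r$.
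\item A \emph{monomial of type} $\gamma\in\Z^n$ is a product $y_{a_1}\cdots y_{a_l}$, $l\geq0$, with $\sum_t\pi(\deg x_{a_t})=\gamma$. We write $R_\gamma$ for the span of these operators. By \eqref{Ecomm}, reordering a monomial only multiplies it by a nonzero scalar. Therefore
\begin{equation}\label{Esplit}
(\beta,\gamma)\text{ is $\Phi$-split}\quad\implies\quad R_{\beta+\gamma}=R_\beta R_\gamma .
\end{equation}
\item For a homogeneous vector $0\neq v\in L$, the chain $F_r=U^{\leq r}v$ is a good filtration, because $Uv=L$. Its degeneration is generated by the class $\bar v\in\gr_0$ of $v$.
\end{itemize}

\subsection{Useful tools}
The first tool converts the simplicity of $L$ into a property of one of its degenerations.

\begin{prop}[Semistable degeneration]\label{Plangton}
Let $\Theta:\Z^n\to\R$ be finitely supported with $\langle\Theta,L\rangle=0$, and let $\eta>0$. Then $L$ has a degeneration $M$ such that
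\[
\langle\Theta,N\rangle\leq\eta\qquad\text{for every submodule }N\subseteq M.
\]
\end{prop}

\begin{proof}[\textnormal{\textbf{Proof}}]
\underline{Step 1}: We reduce to finitely many degrees. Put $t(\nu)=\Theta(\pi(\nu))\,w(\nu)$. The series $\sum_\nu t(\nu)\dim L_\nu$ converges absolutely to $0$. Choose a finite nonempty set $\Sigma$ of degrees occurring in $L$ with $\sum_{\nu\notin\Sigma}|t(\nu)|\dim L_\nu\leq\eta/2$. Set $t$ to zero outside $\Sigma$, and then adjust its value at one point of $\Sigma$. This gives a function $t'$ supported in $\Sigma$ with
\[
\sum_\nu t'(\nu)\dim L_\nu=0,\qquad\sum_\nu|t(\nu)-t'(\nu)|\dim L_\nu\leq\eta .
\]
It now suffices to find a degeneration in which every submodule $N$ satisfies
\begin{equation}\label{Ess}
\sum_{\nu\in\Sigma}t'(\nu)\dim N_\nu\leq0 .
\end{equation}

\underline{Step 2}: For a good filtration $F$, define
\[
\mathcal E(F)=\sum_{\nu\in\Sigma}t'(\nu)\sum_{r\in\Z}r\,\dim(\gr_r)_\nu .
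\]
We claim that $\mathcal E$ takes only finitely many values. For $\nu,\nu'\in\Sigma$, the space $\mathrm{Hom}_\Bbbk(L_\nu,L_{\nu'})$ is finite-dimensional. So there is one integer $r_0$ such that $U_{\nu'-\nu}$ and $U_{\nu'-\nu}\cap U^{\leq r_0}$ have the same image in it, for all $\nu,\nu'\in\Sigma$. Since $L$ is simple, it follows that
\[
U^{\leq r_0}v\ \supseteq\ L_{\nu'}\qquad\text{for all }\nu,\nu'\in\Sigma\text{ and all }0\neq v\in L_\nu .
\]
Shifting the indices of $F$ does not change $\mathcal E(F)$, because $\sum_\nu t'(\nu)\dim L_\nu=0$. So we may assume that $0$ is the least $r$ with $(F_r)_\nu\neq0$ for some $\nu\in\Sigma$. Then $(F_{-1})_\nu=0$ and $(F_{r_0})_\nu=L_\nu$ for all $\nu\in\Sigma$. This leaves finitely many possibilities for the numbers $\dim(\gr_r)_\nu$ with $\nu\in\Sigma$, proving the claim.

\underline{Step 3}: Choose $F$ minimizing $\mathcal E$, and let $N$ be a submodule of its degeneration. Suppose first that $N=\bigoplus_rN^r$ with $N^r\subseteq\gr_r$. Let $F'_{r-1}$ be the preimage of $N^r$ in $F_r$. Then $F_{r-1}\subseteq F'_{r-1}\subseteq F_r$. Also $x_aF'_{r-1}\subseteq F'_{r-1+d_a}$, since $y_aN^r\subseteq N^{r+d_a}$. So $F'$ is a good filtration. Its graded pieces satisfy
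\[
\dim(\gr'_r)_\nu=\dim(\gr_r)_\nu+\dim N^{r+1}_\nu-\dim N^r_\nu .
\]
Hence $\mathcal E(F')=\mathcal E(F)-\sum_\nu t'(\nu)\dim N_\nu$, and the minimality of $\mathcal E(F)$ gives \eqref{Ess}.

For a general submodule $N$, let $N^{\mathrm{top}}_\nu$ be the span of the top components, with respect to $r$, of the nonzero vectors of $N_\nu$. Then $\dim N^{\mathrm{top}}_\nu=\dim N_\nu$. If $u$ is the top component of $v$, then $y_au$ is either zero or the top component of $y_av$. So $N^{\mathrm{top}}$ is a submodule of the kind just treated, and \eqref{Ess} holds for $N$.
\end{proof}

In the next three lemmas, $M$ is any degeneration of $L$, and $c,c':\Z^n\to\R$ are finitely supported.

\begin{lemma}\label{Lmax}
The function $N\mapsto\langle c,N\rangle$ attains a maximum on the submodules of $M$. Among the maximizers there is one that contains all the others. We denote it by $M^c$.
\end{lemma}

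\begin{proof}[\textnormal{\textbf{Proof}}]
The function is bounded. Let $\df(N)\geq0$ be its supremum minus $\langle c,N\rangle$. Counting dimensions in each degree gives
\[
\df(N+N')+\df(N\cap N')=\df(N)+\df(N').
\]
A monotone sequence of submodules stabilizes in each degree, so $\df$ is continuous along it by dominated convergence. Hence $\df\big(\sum_kN_k\big)\leq\sum_k\df(N_k)$ for every countable family of submodules.

Choose $N_k$ with $\df(N_k)\leq2^{-k}$. Then $\bigcap_j\sum_{k\geq j}N_k$ is a maximizer. Only countably many components of $M$ enter $\langle c,\cdot\rangle$, and they are finite-dimensional. In these components, the sum of all maximizers agrees with a countable subsum. So this sum is a maximizer too.
\end{proof}

\begin{lemma}\label{Lshift}
For every $\gamma\in\Z^n$ we have $R_\gamma M^c\subseteq M^{\tau_\gamma c}$.
\end{lemma}

\begin{proof}[\textnormal{\textbf{Proof}}]
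Put $N=M^c$ and $N'=M^{\tau_\gamma c}$. Let $y$ be a monomial of type $\gamma$, of degree $\nu\in\Gamma$. By \eqref{Ecomm}, both $yN$ and the preimage $y^{-1}N'$ are submodules. The operator $y$ induces an isomorphism
\[
N/(N\cap y^{-1}N')\ \longrightarrow\ (N'+yN)/N'
\]
that shifts degrees by $\nu$. Therefore
\[
\langle\tau_\gamma c,N'+yN\rangle-\langle\tau_\gamma c,N'\rangle\ =\ w(\nu)\Big(\langle c,N\rangle-\langle c,N\cap y^{-1}N'\rangle\Big)\ \geq\ 0 .
\]
So $N'+yN$ is a maximizer for $\tau_\gamma c$, and hence $yN\subseteq N'$.
\end{proof}

\begin{lemma}\label{Lconvex}
Put $c_s=c+sc'$ and $f(s)=\langle c_s,M^{c_s}\rangle$ for $s\in\R$. Then $f$ is convex and Lipschitz, hence absolutely continuous. Wherever $f$ is differentiable, $f'(s)=\langle c',M^{c_s}\rangle$.
\end{lemma}

\begin{proof}[\textnormal{\textbf{Proof}}]
The function $f$ is the supremum of the affine functions $s\mapsto\langle c,N\rangle+s\langle c',N\rangle$, whose slopes are bounded. The affine function belonging to $N=M^{c_s}$ lies below $f$ and touches it at $s$.
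\end{proof}

\section{Proof of Theorem \ref{thmA}: The four-term inequality}\label{S3}

We choose a degeneration in which every subspace of $M[\mu]$ expands under $R_{\beta+\gamma}$ at least at the average rate. We then bound this rate using the two intermediate weights.

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmA}}}]
Write
\[
m_0=m(\mu),\quad m_1=m(\mu+\beta),\quad m_2=m(\mu+\gamma),\quad m_3=m(\mu+\beta+\gamma).
\]
We may assume $m_0m_3>0$. Put $K=m_3/m_0$, and fix $\eta>0$.

\underline{Step 1}: Apply Proposition~\ref{Plangton} to $\Theta=K\one_\mu-\one_{\mu+\beta+\gamma}$, and let $M$ be the resulting degeneration. Let $X\subseteq M[\mu]$ be a subspace, and $N$ the submodule it generates. Then $N[\mu]\supseteq X$. By \eqref{Esplit}, $N[\mu+\beta+\gamma]=R_\beta R_\gamma X$. So $\langle\Theta,N\rangle\leq\eta$ gives
\begin{equation}\label{Eexpand}
|R_\beta R_\gamma X|\ \geq\ K|X|-\eta .
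\end{equation}

\underline{Step 2}: For $s>0$ put $c_s=s\one_\mu-\one_{\mu+\beta}$, and define
\[
N^s=M^{c_s},\qquad P^s=M^{\tau_\gamma c_s},\qquad f(s)=\langle c_s,N^s\rangle,\qquad g(s)=\langle\tau_\gamma c_s,P^s\rangle .
\]
We have
\begin{equation}\label{Ebounds}
sm_0-m_1\leq f(s)\leq sm_0,\qquad0\leq g(s)\leq sm_2,
\end{equation}
where the lower bounds come from the submodules $M$ and $0$. By Lemma~\ref{Lconvex}, for almost all $s$,
\[
f'(s)=|N^s[\mu]|\geq0,\qquad sg'(s)-g(s)=|P^s[\mu+\beta+\gamma]|\geq 0 .
\]
Lemma~\ref{Lshift} gives $R_\gamma N^s\subseteq P^s$. As $P^s$ is a submodule, $R_\beta R_\gamma\big(N^s[\mu]\big)\subseteq P^s[\mu+\beta+\gamma]$. Now \eqref{Eexpand} for $X=N^s[\mu]$ yields
\begin{equation}\label{Ediff}
sg'(s)-g(s)\ \geq\ Kf'(s)-\eta\qquad\text{for almost all }s>0 .
\end{equation}

\underline{Step 3}: Fix $a>0$. Divide \eqref{Ediff} by $s^2$ and integrate over $[a,\infty)$. The left side becomes the integral of $(g(s)/s)'$, which is at most $m_2$ by \eqref{Ebounds}. Thus
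\[
m_2+\frac{\eta}{a}\ \geq\ K\int_a^\infty\frac{f'(s)}{s^2}\,ds\ =\ 2K\int_a^\infty\frac{f(s)-f(a)}{s^3}\,ds .
\]
Put $b=a+m_1/m_0$. For $s\geq a$ we have $f(s)-f(a)\geq0$, and also $f(s)-f(a)\geq m_0(s-b)$ by \eqref{Ebounds}. Hence
\[
m_2+\frac{\eta}{a}\ \geq\ 2Km_0\int_b^\infty\frac{s-b}{s^3}\,ds\ =\ \frac{m_3}{b}.
\]
This inequality no longer involves $M$. Letting $\eta\to0$ gives $m_2(am_0+m_1)\geq m_0m_3$. Letting $a\to0$ gives \eqref{A1}.
\end{proof}

\section{Proof of Theorem \ref{thmB}: Type $A$, and a Hodge index inequality}\label{S4}

In this section $\Phi=\Phi_A$. An expression of $\zeta\in\Z^n$ as a sum of roots is the same as a directed multigraph on $[n]$, with one arc $i\to j$ for each summand $\ep_i-\ep_j$. For $S\subseteq[n]$, the number $\zeta(S)$ is the number of arcs leaving $S$ minus the number of arcs entering $S$.

We use the integral max-flow min-cut theorem in the following form (Gale \cite{Ga}). \emph{Let $\beta\in\Z^n$ with $\beta([n])=0$. Some set of arcs has sum $\beta$ if and only if, for every $S\subseteq[n]$, at least $\beta(S)$ arcs leave $S$.}

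\begin{lemma}\label{Lflow}
\textup{(a)} If $\beta([n])=\gamma([n])=0$ and $\beta(S)\gamma(S)\geq0$ for all $S\subseteq[n]$, then $(\beta,\gamma)$ is $\Phi_A$-split.

\textup{(b)} If $\zeta_i>0$, then every expression of $\zeta$ as a sum of roots has a subsum equal to $\ep_i-\ep_j$, for some $j$ with $\zeta_j<0$.
\end{lemma}

\begin{proof}[\textnormal{\textbf{Proof}}]
(a) Take a multigraph with sum $\beta+\gamma$. If $\beta(S)>0$, then $\gamma(S)\geq0$, so at least $(\beta+\gamma)(S)\geq\beta(S)$ arcs leave $S$. Now apply Gale's theorem.

(b) Let $S$ be the set of vertices reachable from $i$, including $i$. No arc leaves $S$, so $\zeta(S)\leq0$. Hence $\zeta_j<0$ for some $j\in S$. Take the arcs of a path from $i$ to $j$.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmB}, parts (B1) and (B2)}}]
Part (B1) follows from Theorem~\ref{thmA} and Lemma~\ref{Lflow}(a). For log-concavity along $\beta$, apply it to the pairs $(i\beta,j\beta)$.

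For (B2), let $m(\mu)m(\mu')>0$ and $\mu_i>\mu'_i$. Take a homogeneous $0\neq v\in L[\mu']$, and the degeneration $M$ given by $F_r=U^{\leq r}v$. It is generated by $\bar v$, and $M[\mu]\neq0$. So $y\bar v\neq0$ for some monomial $y$ of type $\mu-\mu'$. By Lemma~\ref{Lflow}(b), $y$ is a nonzero multiple of both $y'y''$ and $y''y'$, where $y',y''$ are monomials, $y'$ has type $\ep_i-\ep_j$, and $\mu_j<\mu'_j$. Therefore
\[
0\neq y'\bar v\in M[\mu'+\ep_i-\ep_j],\qquad0\neq y''\bar v\in M[\mu-\ep_i+\ep_j].\qedhere
\]
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmB}, part (B3)}}]
Write $\mu_{ij}=\mu+\ep_i+\ep_j$ and $m_{ij}=m(\mu_{ij})$. Sums over $i,j$ run over all ordered pairs. We show that for $\theta\in\R^n$,
\begin{equation}\label{Ehodge}
\sum_{i,j}m_{ij}\theta_i=0\qquad\implies\qquad\sum_{i,j}m_{ij}\theta_i\theta_j\leq0 .
\end{equation}
Then the matrix is negative semidefinite on a subspace of codimension at most one, which proves (B3).

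Fix such a $\theta$, and $\eta>0$. The function $\Theta=\sum_{i,j}(\theta_i+\theta_j)\one_{\mu_{ij}}$ satisfies $\langle\Theta,L\rangle=0$. Let $M$ be a degeneration given by Proposition~\ref{Plangton}. For $s\in\R$ and $i,j\in[n]$, define
\[
c^j_s=\sum_k(\theta_k-s)\one_{\mu_{kj}},\qquad X_{ij}=M^{c^j_s}[\mu_{ij}] .
\]
The spaces $X_{ij}$ depend on $s$. Note that $X_{ij}$ and $X_{ji}$ are two possibly different subspaces of $M[\mu_{ij}]$.

\underline{Step 1}: We claim that for every $s$,
\begin{equation}\label{Eslice}
\sum_{i,j}(\theta_i+\theta_j)\,|X_{ij}|\ \leq\ \eta .
\end{equation}
As $M^{c^j_s}$ is a submodule, $R_{\ep_k-\ep_i}X_{ij}\subseteq X_{kj}$. As $c_s^l=\tau_{\ep_l-\ep_j}c_s^j$, Lemma~\ref{Lshift} gives $R_{\ep_l-\ep_j}X_{ij}\subseteq X_{il}$. Both inclusions then also hold for each of the symmetric arrays
\[
X^+_{ij}=X_{ij}+X_{ji},\qquad X^-_{ij}=X_{ij}\cap X_{ji}.
\]
Next, for all $i,j,k,l$,
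\[
R_{\ep_k+\ep_l-\ep_i-\ep_j}\ =\ R_{\ep_k-\ep_i}R_{\ep_l-\ep_j}+R_{\ep_k-\ep_j}R_{\ep_l-\ep_i}.
\]
If $k\in\{i,j\}$, this holds because $1\in R_0$. Otherwise it follows from Lemma~\ref{Lflow}(b) at the vertex $k$. We conclude that $R_{\mu_{kl}-\mu_{ij}}X^\pm_{ij}\subseteq X^\pm_{kl}$. So the submodule $N^\pm$ generated by all the $X^\pm_{ij}$ has $N^\pm[\mu_{ij}]=X^\pm_{ij}$. Since $|X^+_{ij}|+|X^-_{ij}|=|X_{ij}|+|X_{ji}|$, we obtain
\[
2\sum_{i,j}(\theta_i+\theta_j)\,|X_{ij}|\ =\ \langle\Theta,N^+\rangle+\langle\Theta,N^-\rangle\ \leq\ 2\eta .
\]

\underline{Step 2}: We integrate \eqref{Eslice} with respect to $s$. Put
\[
f_j(s)=\big\langle c^j_s,M^{c^j_s}\big\rangle=\sum_i(\theta_i-s)|X_{ij}|,\qquad a_j=\sum_i\theta_im_{ij},\qquad b_j=\sum_im_{ij}.
\]
By Lemma~\ref{Lconvex}, $f_j'(s)=-\sum_i|X_{ij}|$ for almost all $s$. For such $s$, \eqref{Eslice} reads
\begin{equation}\label{Eslice2}
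\sum_j\Big(f_j(s)-(s+\theta_j)f_j'(s)\Big)\ \leq\ \eta .
\end{equation}
Fix $T>\max_i|\theta_i|$. Then $f_j(T)=0$ and $f_j(-T)=a_j+Tb_j$. The submodules $0$ and $M$ show that $f_j(s)\geq0$ and $f_j(s)\geq a_j-sb_j$ for all $s$. We integrate by parts, and use the second bound on $[-T,0]$ and the first on $[0,T]$:
\begin{align*}
\int_{-T}^T\Big(f_j(s)-(s+\theta_j)f_j'(s)\Big)ds
&=2\int_{-T}^Tf_j(s)\,ds+(\theta_j-T)(a_j+Tb_j)\\
&\geq2Ta_j+T^2b_j+(\theta_j-T)(a_j+Tb_j)\\
&=\theta_ja_j+T(a_j+\theta_jb_j).
\end{align*}
The hypothesis in \eqref{Ehodge} and the symmetry of $(m_{ij})$ give $\sum_ja_j=\sum_j\theta_jb_j=0$. So summing over $j$ and using \eqref{Eslice2} yields
\[
\sum_{i,j}m_{ij}\theta_i\theta_j=\sum_j\theta_ja_j\ \leq\ 2T\eta .
\]
As $\eta>0$ was arbitrary, \eqref{Ehodge} follows.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of the last assertion of Theorem \ref{thmB}}}]
The module $L$ is generated by one homogeneous vector, so $\mu([n])$ is constant on the support of $m$. Hence $P_\xi$ is a homogeneous polynomial, say of degree $d$. Its support is the intersection of a translate of the support of $m$ with $\Z_{\geq0}^n$. An exchange between two points of $\Z_{\geq0}^n$ stays in $\Z_{\geq0}^n$, so this set is M-convex by (B2). If $\kappa\in\Z_{\geq0}^n$ has $\kappa([n])=d-2$, the Hessian of $\partial^\kappa P_\xi$ is the matrix in (B3) for $\mu=\kappa-\xi$.
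\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Corollary \ref{Cfree}}}]
Note that $\beta([n])=0$. By (B1), the numbers $m(\mu+k\beta)$, $k\geq0$, form an infinite log-concave sequence of positive integers. Such a sequence is nondecreasing, since after one decrease it would tend to $0$. We may assume $m(\mu')>0$. For large $k$, the vectors $\beta$ and $\gamma=\mu-\mu'+k\beta$ satisfy the hypothesis of (B1). So
\[
m(\mu'+\beta)\,m(\mu+k\beta)\ \geq\ m(\mu')\,m\big(\mu+(k+1)\beta\big)\ \geq\ m(\mu')\,m(\mu+k\beta).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thmC}: Sublattices for the other root systems}\label{S5}

By Theorem~\ref{thmA}, we only need to show that the relevant pairs are split. For (C1) we reduce to type $A$ by an Eulerian orientation, as in the usual proof of Petersen's $2$-factor theorem.

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmC}, part (C1)}}]
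Let $\mathbf e_{-n},\ldots,\mathbf e_n$ be the standard basis of $\Z^{2n+1}$. Define $\mathrm{pr}:\Z^{2n+1}\to\Z^n$ by $\mathrm{pr}(\mathbf e_{\pm i})=\pm\ep_i$ for $i\in[n]$, and $\mathrm{pr}(\mathbf e_0)=0$. For $\zeta\in2\Z^n$ put
\[
\tilde\zeta=\tfrac12\sum_{i\in[n]}\zeta_i(\mathbf e_i-\mathbf e_{-i}),\qquad\text{so that }\ \mathrm{pr}(\tilde\zeta)=\zeta .
\]

Take an expression of $\zeta=\beta+\gamma$ as a sum of elements of $\Phi_{BC}$. Each summand has the form
\[
\mathrm{pr}(\mathbf e_a-\mathbf e_b)=\mathrm{pr}(\mathbf e_{-b}-\mathbf e_{-a}),\qquad a\neq b .
\]
Draw for it an edge between $|a|$ and $|b|$, which may be a loop. This gives a multigraph on $\{0,1,\ldots,n\}$. The degree of $i\in[n]$ is congruent to $\zeta_i$ modulo $2$, so it is even. Then the degree of $0$ is even too. Hence the edges can be oriented so that the in-degree equals the out-degree at each vertex.

Lift a summand to $\mathbf e_a-\mathbf e_b$ if its edge is oriented from $|a|$ to $|b|$, and to $\mathbf e_{-b}-\mathbf e_{-a}$ otherwise. Let $\sigma$ be the sum of the lifts. The balance of degrees says that $\sigma_0=0$ and $\sigma_i+\sigma_{-i}=0$ for $i\in[n]$. Also $\sigma_i-\sigma_{-i}=\zeta_i$. Thus $\sigma=\tilde\beta+\tilde\gamma$.

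For $S\subseteq\{-n,\ldots,n\}$, the vector $u=\sum_{a\in S}\mathrm{pr}(\mathbf e_a)$ lies in $\{0,\pm1\}^n$, and
\[
\tilde\beta(S)\,\tilde\gamma(S)=\tfrac14(\beta\cdot u)(\gamma\cdot u)\geq0 .
\]
By Lemma~\ref{Lflow}(a) in $\Z^{2n+1}$, some of the lifts sum to $\tilde\beta$. The corresponding summands sum to $\beta$. So $(\beta,\gamma)$ is $\Phi$-split.
\end{proof}

For (C2) we use the standard rounding argument for dilates of lattice polytopes; compare \cite{EW}.

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmC}, part (C2)}}]
Put $s=|\Phi|+1$, and let $\beta=sD\zeta$ with $\zeta\in\Z^n$. It suffices to show that $(\beta,j\beta)$ is $\Phi$-split for every $j\geq1$. Indeed, removing subsums equal to $\beta$ one at a time then shows that $(i\beta,j\beta)$ is $\Phi$-split for all $i,j\geq0$.

Let $B$ be the matrix with columns $\Phi$. An expression of $(j+1)\beta$ is a vector $z\in\Z_{\geq0}^\Phi$ with $Bz=(j+1)\beta$. Then $z/\big((j+1)s\big)$ lies in the polyhedron
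\[
\mathcal P=\{x\in\R_{\geq0}^\Phi\mid Bx=D\zeta\}.
\]
The vertices of $\mathcal P$ are integral, by Cramer's rule and the choice of $D$. Every point of $\mathcal P$ is a convex combination of vertices plus a nonnegative vector. By Carath\'eodory's theorem, $s$ vertices suffice. So there are vertices $u_1,\ldots,u_s$ and real numbers $t_l\geq0$ such that
\[
z\geq\sum_{l=1}^st_lu_l\ \text{ coordinatewise},\qquad\sum_{l=1}^st_l=(j+1)s\geq2s .
\]
Then $\sum_l\lfloor t_l\rfloor\geq s$. Choose integers $0\leq n_l\leq t_l$ with $\sum_ln_l=s$. The integer vector $x=\sum_ln_lu_l$ satisfies $0\leq x\leq z$ and $Bx=sD\zeta=\beta$, as required.
\end{proof}

\section{Proof of Theorem \ref{thmD}: Modular and affine modules, and sharpness}\label{S6}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmD}}}]
In each case we exhibit $m$ as the multiplicity function of a simple admissible module over a $\Phi$-algebra. Theorems~\ref{thmB} and~\ref{thmC} then apply.

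\underline{Case (D1)}: Let $G$ be the group, and $\mathfrak g$ its Lie algebra. The maximal torus grades $\mathfrak g$ by $Q\subseteq\Z^n$, with degrees in $\Phi\cup\{0\}$. So $U(\mathfrak g)$ is a $\Phi$-algebra, in the basic case. Placing $L(\lambda)_{\lambda+\mu}$ in degree $\mu$ makes $L(\lambda)$ a finite-dimensional graded $U(\mathfrak g)$-module. By Curtis' theorem \cite[II.3.15]{Ja}, a simple $G$-module with restricted highest weight is simple over $\mathfrak g$.

\underline{Case (D2)}: Let $\mathfrak g$ be the affine algebra, and $\Gamma=Q\oplus\Z\delta$ its root lattice. Put
\[
\pi(\mu-k\delta)=\mu,\qquad w(\mu-k\delta)=q^k .
\]
The real roots of $\mathfrak g$ are the elements of $\Phi+\Z\delta$, with multiplicity one. The imaginary roots are the nonzero multiples of $\delta$, with multiplicity the rank of $\Phi$ \cite[Chapter 7]{Kac}. So $U(\mathfrak g)$ is a $\Phi$-algebra. Placing $L(\lambda)_{\lambda+\nu}$ in degree $\nu$ makes $L(\lambda)$ a simple graded module with multiplicity function $m$.

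It remains to check admissibility. The number of positive roots of a given height, counted with multiplicity, is bounded by a constant $C$. By the PBW theorem, for $0<t<1$,
\[
\sum_\nu\dim L(\lambda)_{\lambda-\nu}\ t^{\height(\nu)}\ \leq\ \prod_{h\geq1}(1-t^h)^{-C}\ <\ \infty .
\]
Take $t=q^{1/\height(\delta)}$, and keep only the terms with $\nu\in-\mu+\Z\delta$. This gives $m(\mu)<\infty$.

\underline{Inequality \eqref{D3}}: One can pass from $\mu'$ down to $\mu$ through dominant weights, subtracting one positive root at each step. (For partitions, this moves one box at a time.) So assume $\mu=\mu'-\alpha$ with $\alpha$ a positive root. Then $k=\langle\mu',\alpha^\vee\rangle\geq2$. Log-concavity along $-\alpha$ gives
\[
\dim L(\lambda)_{\mu'-\alpha}\cdot\dim L(\lambda)_{\mu'-(k-1)\alpha}\ \geq\ \dim L(\lambda)_{\mu'}\cdot\dim L(\lambda)_{\mu'-k\alpha}.
\]
On each side the two factors are equal, because the character is invariant under the reflection $s_\alpha$. Taking square roots gives \eqref{D3}.
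\end{proof}

We next verify Example~\ref{Exalg}(2).

\begin{lemma}\label{Lquantum}
With their root lattice gradings, $Y(\mathfrak{gl}_n)$ and $U_v(\mathfrak{sl}_n)$, $v\in\C\setminus\{0,\pm1\}$, are $\Phi_A$-algebras.
\end{lemma}

\begin{proof}[\textnormal{\textbf{Proof}}]
The generator $t_{ij}^{(r)}$ of the Yangian has degree $\ep_i-\ep_j$. Assign to it the integer $d=r$. With $t_{ij}^{(0)}=\delta_{ij}$, the defining relations \cite[Section 1.1]{Mol}
\[
\big[t_{ij}^{(r)},t_{kl}^{(s)}\big]=\sum_{a=1}^{\min(r,s)}\Big(t_{kj}^{(a-1)}t_{il}^{(r+s-a)}-t_{kj}^{(r+s-a)}t_{il}^{(a-1)}\Big)
\]
give Definition~\ref{Dalg}(ii).

For $U_v(\mathfrak{sl}_n)$, list the positive roots $\beta_1,\ldots,\beta_N$ using a reduced word for the longest Weyl group element. Take as generators the $K_i^{\pm1}$ with $d=0$, and the root vectors $E_{\beta_t},F_{\beta_t}$ with
\[
d=(2n)^{N+1}\height(\beta_t)+(2n)^t .
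\]
The $K_i^{\pm1}$ commute with all generators up to scalars. For $s<t$, the Levendorskii--Soibelman relations \cite[\S1.7]{DCK} say that $E_{\beta_s}$ and $E_{\beta_t}$ commute up to a power of $v$, modulo monomials of degree $\beta_s+\beta_t$ in the $E_{\beta_u}$ with $s<u<t$. Such a monomial has fewer than $2n$ factors, so its total $d$ is smaller than that of $E_{\beta_s}E_{\beta_t}$. The same holds for the $F$'s. Finally, $[E_{\beta_s},F_{\beta_t}]$ is a combination of words in the $K_i^{\pm1}$ and the simple root vectors, each containing $\height(\beta_s)+\height(\beta_t)-2<2n$ simple root vectors. These words have smaller total $d$ than $E_{\beta_s}F_{\beta_t}$.
\end{proof}

We conclude by showing that the hypotheses of our theorems are needed. First, (B1) lists exactly the pairs for which \eqref{A1} always holds in type $A$.

\begin{prop}\label{Psharp}
Let $\beta([n])=\gamma([n])=0$, and suppose $\beta(S)\gamma(S)<0$ for some $S\subseteq[n]$. Then \eqref{A1} fails for some finite-dimensional simple $\mathfrak{gl}_n(\C)$-module.
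\end{prop}

\begin{proof}[\textnormal{\textbf{Proof}}]
By symmetry assume $\beta(S)>0>\gamma(S)$. Let $\lambda=t\cdot n!\cdot(n,n-1,\ldots,1)$ for a large integer $t$. The weights of $L(\lambda)$ are the $\zeta\in\Z^n$ with $\zeta([n])=\lambda([n])$ and
\[
\zeta(S')\leq\lambda_1+\cdots+\lambda_{|S'|}\qquad\text{for all }\ \emptyset\neq S'\subsetneq[n].
\]
Let $\mu_0$ be the average of the vertices of the facet given by $S'=S$. It is a lattice point. At $\mu_0$ all the other inequalities are strict, with slack proportional to $t$. Put $\mu=\mu_0$ if $(\beta+\gamma)(S)\leq0$, and $\mu=\mu_0-\beta-\gamma$ otherwise. For large $t$, both $\mu$ and $\mu+\beta+\gamma$ are weights. But $\mu+\beta$ violates the inequality for $S$, so it is not a weight.
\end{proof}

\begin{example}\label{Exsharp}
(1) \emph{Simplicity.} Over $\mathfrak{sl}_4(\C)$, let $V$ be the quotient of the Verma module $M(0)$ by the submodule generated by $f_1f_3\cdot M(0)_0$. Then $-2\alpha_1$ and $-2\alpha_3$ are weights of $V$, but their midpoint is not. Such holes are the subject of \cite{Teja,KT}; see also \cite{KMS}.

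(2) \emph{Restrictedness.} In characteristic $p$, the $SL_2$-module $L(p)$ is the Frobenius twist of the natural module. Its only weights are $\pm p$, so its root string is broken.

(3) \emph{The sublattice.} As observed in \cite{HMMS}, the $14$-dimensional simple module over $\mathfrak{so}_5(\C)\cong\mathfrak{sp}_4(\C)$ is not log-concave along the short roots. In the coordinates of $B_2$, its multiplicities at $2\ep_1,\ \ep_1,\ 0$ are $1,1,2$.

(4) \emph{The sum over $k$.} The vacuum module over $\widehat{\mathfrak{sl}}_2$ at an irrational level is simple. It has a PBW basis in the elements $e_{-j},h_{-j},f_{-j}$, $j\geq1$. In energy $4$, the basis vectors of weights $4\alpha$, $3\alpha$ and $2\alpha$ are
\[
e_{-1}^4;\qquad e_{-1}^3h_{-1},\ e_{-1}^2e_{-2};\qquad
e_{-1}^3f_{-1},\ e_{-1}^2h_{-1}^2,\ e_{-1}^2h_{-2},\ e_{-1}e_{-2}h_{-1},\ e_{-1}e_{-3},\ e_{-2}^2 .
\]
The sequence $1,2,6$ is not log-concave. So in affine type the individual multiplicities can fail to be log-concave along a real root, although the string functions are log-concave.
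\end{example}

\end{document}
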